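\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Sharp convergence to the steady state for the SSEP]{Sharp convergence to the non-equilibrium steady state for the SSEP on arbitrary networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the symmetric simple exclusion process on a finite network, coupled to reservoirs with arbitrary densities in $[\eps,1-\eps]$ and started from any product measure, deterministic configurations included. Once the time is large compared with the lifetime of one particle, the total variation distance to the steady state is close to $\|\mc N(\sqrt{2H},1)-\mc N(0,1)\|_{\TV}$, where $H$ is the relative entropy. The error bound is uniform over all networks. Under a geometric condition we compute $H$ from the mean density and the stationary covariance. This gives the explicit cut-off profile on the cube in every dimension, for every continuous boundary density with values in $(0,1)$.
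\end{abstract}

\maketitle

\section{Introduction}

A sequence of Markov chains has \emph{cut-off} if its distance to stationarity drops from almost one to almost zero in a window that is short compared with the mixing time. The limit of the distance inside this window is the \emph{cut-off profile}. For the symmetric simple exclusion process (SSEP) on the circle, Lacoin \cite{Lac} showed that the profile is given by
\[
\mc G(a):=\|\mc N(a,1)-\mc N(0,1)\|_{\TV}.
\]
Chen \cite{Chen26} recently obtained the profile on tori of higher dimension, and Hermon, Kozma and Salez \cite{HKS} proved cut-off on a large class of graphs. These results concern the conservative dynamics.

With reservoirs, the mixing time on the segment was estimated in \cite{GNS}. Gon\c calves, Jara, Marinho and Menezes \cite{GJMM} found the profile on the segment when both reservoirs have the same density and the initial measure is a product measure with a smooth density profile. Salez \cite{Sal} characterized cut-off on arbitrary networks, again for reservoirs of one common density. In both cases the invariant measure is a product measure.

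When the densities differ, the chain is not reversible and its steady state has long-range correlations \cite{Spo}. Tran \cite{Tra} proved cut-off with a diffusive window on the segment. On general graphs, Schulman and Sinclair \cite{SS} determined the mixing time up to logarithmic factors. A profile in any dimension, with or without reservoirs, was announced in the preprint \cite{Chen21}. The later papers \cite{Tra,HKS} treat the corresponding cut-off questions as open, and we do not use that preprint.

In this article we remove from the theorem of \cite{GJMM} the restrictions on the graph, on the equality of the densities and on the regularity of the initial state. On every network we prove that
\[
\|\mu_t-\bar\mu\|_{\TV}\approx\mc G\big(\sqrt{2H(\mu_t|\bar\mu)}\big),
\]
where $\mu_t$ is the law at time $t$ and $\bar\mu$ is the steady state. Under a geometric condition, $2H$ can be replaced by $\ip{v_t}{\Sigma^{-1}v_t}$, where $v_t$ is the deviation of the mean density and $\Sigma$ is the covariance matrix of $\bar\mu$. On the $d$-dimensional cube this yields an explicit profile.

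Instead of approximating $\mu_t$ and $\bar\mu$ by product measures, we join them by a polynomial path of measures, whose generating function turns out to have no zeros in a large complex domain. This rests on the stability theory of Borcea, Br\"and\'en and Liggett \cite{BBL}, and on a version of the barrier argument of Marcus, Spielman and Srivastava \cite{MSS} and of Anari and Oveis Gharan \cite{AO}. As in \cite{AASV}, the absence of zeros bounds the influence of the sites on one another. We then reveal the sites in random order, in the spirit of localization schemes \cite{CE}, and a Lindeberg-type interpolation shows that the log-likelihood ratio is nearly Gaussian.

Section \ref{s2} contains the results, and Section \ref{s3} reduces them to three estimates. The zero-free region is established in Section \ref{s4} and its consequences in Section \ref{s5}. Section \ref{s6} compares total variation with entropy, and Section \ref{s7} computes the entropy. The appendices treat the stationary covariance on the cube and two examples that show the role of the hypotheses.

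\section{Notation and main results}\label{s2}

Fix $\eps\in(0,\frac12]$. A \emph{network} consists of a set $V$ of $N\ge2$ sites, conductances $c_{xy}=c_{yx}\ge0$, reservoir rates $\kappa(x)\ge0$ and reservoir densities $\rho(x)\in[\eps,1-\eps]$. The edges are the pairs with $c_{xy}>0$. We assume that $\kappa$ does not vanish identically on any connected component.

For $\eta\in\{0,1\}^V$, let $\eta^{x,y}$ be obtained by exchanging the values at $x$ and $y$, and let $\eta^{x\to a}$ be obtained by setting the value at $x$ to $a$. The SSEP with reservoirs has generator
\[
\mf Lg(\eta)=\sum_{\{x,y\}}c_{xy}\big(g(\eta^{x,y})-g(\eta)\big)+\sum_x\kappa(x)\big(J_xg(\eta)-g(\eta)\big),
\]
where $J_xg(\eta)=\rho(x)g(\eta^{x\to1})+(1-\rho(x))g(\eta^{x\to0})$. Let $P_t$ be its semigroup and $\bar\mu$ its invariant measure. Let $u$ and $\Sigma$ be the mean and the covariance matrix of $\eta$ under $\bar\mu$. We put $\|v\|_*:=\ip v{\Sigma^{-1}v}^{1/2}$, where $\ip\cdot\cdot$ is the Euclidean product on $\bb R^V$.

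A single particle, killed by the reservoirs, has generator
\[
\Delta h(x)=\sum_yc_{xy}(h(y)-h(x))-\kappa(x)h(x).
\]
Its survival probability is $r_t:=e^{t\Delta}1$. Our small parameter is
\[
\delta(t):=\max_xr_{t/2}(x).
\]
If $t_{\rm hit}$ is the largest expected lifetime of the particle, Markov's inequality gives $\delta(t)\le2^{-\lfloor t/(4t_{\rm hit})\rfloor}$.

Let $\nu$ be the product measure with densities $u_0:V\to[0,1]$. Deterministic configurations are allowed. We write
\[
\mu_t:=\nu P_t,\qquad D(t;\nu):=\|\mu_t-\bar\mu\|_{\TV},\qquad v_t:=e^{t\Delta}(u_0-u),
\]
so that $u+v_t$ is the mean of $\mu_t$. Relative entropy is denoted by $H(\cdot|\cdot)$. Unless stated otherwise, $C$ is a constant that depends only on $\eps$ and may change from line to line.

\begin{theorem}\label{t1}
For every network, every product measure $\nu$ and every $t\ge0$,
\[
\Big|D(t;\nu)-\mc G\big(\sqrt{2H(\mu_t|\bar\mu)}\big)\Big|\le C\delta\log\frac e\delta,\qquad\text{where }\delta=\delta(t).
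\]
\end{theorem}

A \emph{routing} is a partition of $V$ into $m$ blocks, together with a self-avoiding path $\Pi_{xy}$ from $x$ to $y$ for all $x\neq y$ in a common block. Its \emph{congestion} is
\[
\tau:=\max_{e}\frac1{c_e}\sum_{B}\frac1{|B|}\sum_{x,y\in B:\ e\in\Pi_{xy}}|\Pi_{xy}|,
\]
where $e$ runs over edges, $B$ over blocks, and $|\Pi_{xy}|$ is the number of edges of the path.

\begin{theorem}\label{t2}
For every network, every routing, every product measure $\nu$ and every $t>0$,
\[
\big|D(t;\nu)-\mc G(\|v_t\|_*)\big|\le C\Big(\delta\log\frac e\delta+\sqrt m\,\delta+\frac{\tau\log^4N}t+\frac1N\Big),\qquad\text{where }\delta=\delta(t/2).
\]
\end{theorem}

We now specialize to the cube. Fix $d\ge1$ and a continuous function $\varrho:\partial[0,1]^d\to(0,1)$, with harmonic extension $\bar u$. Let $V_n=\{1,\dots,n-1\}^d$, with conductance $n^2$ between nearest neighbors. Each neighbor $z\in\bb Z^d\setminus V_n$ of a site $x\in V_n$ acts on $x$ as a reservoir of rate $n^2$ and density $\varrho(z/n)$. Several reservoirs at one site amount to a single one, with the total rate and the average density. We write $D_n$ and $u^n$ for $D$ and $u$.

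For $k\in\{1,2,\dots\}^d$ put $e_k(x)=2^{d/2}\prod_i\sin(\pi k_ix_i)$ and $\lambda_k=\pi^2|k|^2$. Define an operator $\mc C$ on $L^2([0,1]^d)$ by
\begin{equation}\label{C}
\ip{e_j}{\mc Ce_k}=\frac2{\lambda_j+\lambda_k}\int\bar u(1-\bar u)\,\nabla e_j\cdot\nabla e_k\,dx .
\end{equation}
This is the covariance predicted by fluctuating hydrodynamics \cite{Spo}. By Lemma \ref{la}, it is bounded and has a bounded inverse.

\begin{theorem}\label{t3}
The following hold in every dimension $d\ge1$.
\begin{enumerate}
\item[(i)] If $t_n/\log\log n\to\infty$, then $D_n(t_n;\nu)-\mc G(\|v_{t_n}\|_*)\to0$, uniformly over product measures $\nu$.
\item[(ii)] Let $\lambda$ be one of the numbers $\lambda_k$. Let $\nu_n$ be product measures with densities $u_0^n$, and put $\alpha_k^n:=n^{-d}\sum_x(u_0^n-u^n)(x)e_k(x/n)$. Assume that $\alpha^n_k\to\alpha_k$ when $\lambda_k=\lambda$, and that $\alpha_k^n=o(n^{-\frac d2(1-\lambda_k/\lambda)})$ when $\lambda_k<\lambda$. Then, for every $b\in\bb R$,
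\[
\lim_{n\to\infty}D_n\Big(\frac d{2\lambda}\log n+\frac b\lambda;\nu_n\Big)=\mc G(\gamma e^{-b}),\qquad\gamma:=\ip\phi{\mc C^{-1}\phi}^{1/2},\quad\phi:=\sum_{\lambda_k=\lambda}\alpha_ke_k .
\]
\item[(iii)] Let $\mathbf 1=(1,\dots,1)$. For every $b\in\bb R$, the worst-case distance satisfies
\[
\lim_{n\to\infty}\max_\eta D_n\Big(\frac{\log n}{2\pi^2}+\frac b{d\pi^2};\delta_\eta\Big)=\mc G(\gamma_*e^{-b}),
\]
where $\gamma_*:=\max\{\ip{\bar u}{e_{\mathbf 1}},\ip{1-\bar u}{e_{\mathbf 1}}\}\,\ip{e_{\mathbf 1}}{\mc C^{-1}e_{\mathbf 1}}^{1/2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
If $d=1$ and $\varrho\equiv\rho$, then $\mc C$ is multiplication by $\rho(1-\rho)$. If $u_0^n$ samples a Lipschitz profile, then $\alpha_k^n$ is within $O(1/n)$ of the corresponding Fourier coefficient. Thus (ii) contains the main theorem of \cite{GJMM}, for the class of profiles used in its proof.
\end{remark}

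\begin{remark}
Appendix \ref{sb} shows that two natural strengthenings are false. The entropy in Theorem \ref{t1} cannot be replaced by $\frac12\|v_t\|_*^2$ on every network. The condition $\delta(t)\to0$ cannot be replaced by the condition that $t$ be much larger than the relaxation time. Our method does not cover reservoirs of density $0$ or $1$, and we do not claim that the error terms are optimal.
\end{remark}

\section{Proof of the main theorems}\label{s3}

For $\theta\in[0,1]$, sample a configuration from $\bar\mu$ and, independently at each site $x$ with probability $\theta$, replace its value by a Bernoulli variable of mean $u_0(x)$. Call the resulting law $\nu^\theta$, and put $\mu_t^\theta:=\nu^\theta P_t$. Then $\mu_t^0=\bar\mu$, $\mu_t^1=\mu_t$, and $\mu^\theta_t$ has mean $u+\theta v_t$. We drop the index $t$ when it is fixed. In terms of the spins $\xi(x):=2\eta(x)-1$, define the polynomial
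\[
Z(\theta,w):=\sum_\eta\mu^\theta(\eta)\prod_x\big(1+w_x\xi(x)\big).
\]
Put $Y:=1/(1-\eps)$. We denote by $\delta_0\in(0,\eps/160]$ a sufficiently small constant that depends only on $\eps$. The next three results are proved in Sections \ref{s4}, \ref{s6} and \ref{s7}.

\begin{theorem}\label{t4}
If $\delta=\delta(t)\le\delta_0$, then $Z$ has no zero in
\[
\mc D:=\big\{(\theta,w)\in\bb C\times\bb C^V:\ |\theta|<\eps/(60\delta),\ \|w\|_\infty<Y\big\}.
\]
\end{theorem}

\begin{theorem}\label{t5}
Let $\delta=\delta(t)\le\delta_0$, $\theta\in[0,1]$ and $H=H(\mu^\theta|\bar\mu)$. Then
\[
\big|\|\mu^\theta-\bar\mu\|_{\TV}-\mc G(\sqrt{2H})\big|\le C\delta\log\frac e\delta
\qquad\text{and}\qquad
\Var_{\mu^\theta}\Big(\log\frac{\mu^\theta}{\bar\mu}\Big)\le2(1+C\delta)H .
\]
\end{theorem}

\begin{theorem}\label{t6}
Suppose that $\delta=\delta(t/2)$ and $\chi:=\tau\log^4N/t$ are both at most $\delta_0$. Then
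\[
(1-C\delta)\|v_t\|_*\le\sqrt{2H(\mu_t|\bar\mu)}\le(1+C\delta+C\chi)\|v_t\|_*+C\sqrt m\,\delta+C/N .
\]
\end{theorem}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
The left-hand sides are at most $1$, so we may assume that $\delta\le\delta_0$ and, for Theorem \ref{t2}, that $\chi\le\delta_0$. Theorem \ref{t1} is the case $\theta=1$ of Theorem \ref{t5}. The function $\mc G$ is increasing, and both $\mc G'(a)$ and $a\mc G'(a)$ are bounded on $[0,\infty)$. Since $\delta(t)\le\delta(t/2)$, Theorem \ref{t2} follows from Theorems \ref{t1} and \ref{t6}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Here constants depend on $d$ and $\varrho$. We have $t_{\rm hit}\le C$, so $\delta(t)\le Ce^{-t/C}$. Let $j=\lceil\log^2n\rceil$ and cut $V_n$ into $m=j^d$ boxes with sides comparable to $n/j$. Join two sites of a box by adjusting one coordinate after another. Each path has at most $Cn/j$ edges, and each edge lies on at most $C(n/j)^{d+1}$ paths. Hence $\tau\le Cj^{-2}$, and the error in Theorem \ref{t2} is at most $C(e^{-t/C}\log^dn+1/t+1/N)$. This proves (i).

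The vectors $e_k^n(x)=n^{-d/2}e_k(x/n)$, $k\in V_n$, form an orthonormal eigenbasis of $-\Delta$. The eigenvalues $\lambda_k^n=4n^2\sum_i\sin^2(\pi k_i/2n)$ satisfy $\lambda_k^n\ge4|k|^2$ and, for fixed $k$, $\lambda_k^n=\lambda_k+O(n^{-2})$. At the time $t$ in (ii),
\[
\ip{v_t}{e_k^n}=n^{d/2}\alpha_k^ne^{-\lambda_k^nt}.
\]
This tends to $\alpha_ke^{-b}$ if $\lambda_k=\lambda$, and to $0$ if $\lambda_k<\lambda$. For large $n$ the remaining eigenvalues exceed some fixed $\lambda'>\lambda$, so the remaining modes have total norm at most $n^{d/2}e^{-\lambda't}\to0$. Lemma \ref{la} gives $\|v_t\|_*\to\gamma e^{-b}$, and (ii) follows from (i).

For (iii), apply (ii) with $\lambda=\lambda_{\mathbf 1}$ along subsequences. Since $e_{\mathbf 1}\ge0$, the quantity $|\alpha_{\mathbf 1}^n|$ is largest for the empty or the full configuration. Its limits in these two cases are $\ip{\bar u}{e_{\mathbf 1}}$ and $\ip{1-\bar u}{e_{\mathbf 1}}$.
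\end{proof}

\section{The zero-free region}\label{s4}

A polynomial is \emph{stable} if it has no zero with all variables in the open upper half-plane $\bb H$. It is \emph{real stable} if its coefficients are also real, and \emph{multi-affine} if it has degree at most one in each variable. We use the following known facts; see \cite{BBL,Wag}.
\begin{enumerate}
\item[(S1)] Products, partial derivatives, specializations of a variable to a real value, and locally uniform limits of stable polynomials are stable or identically zero.
\item[(S2)] Let $P$ be multi-affine and stable. Every convex combination of $P$ and the polynomial obtained by exchanging two variables is stable. For $a\ge0$, $P-a\partial_i\partial_jP$ is stable or zero (the Lieb--Sokal lemma).
\item[(S3)] If $P$ is multi-affine and real stable, then $P\,\partial_i\partial_jP\le\partial_iP\,\partial_jP$ at real points.
\item[(S4)] A multi-affine stable polynomial with non-negative coefficients has no zero with all variables in the open right half-plane. Indeed, its homogenization is stable \cite[Theorem 4.5]{BBL}, and one can multiply all variables by $i$.
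\item[(S5)] Suppose that $\sum_Sa_Sz^S$ has no zero for $\|z\|_\infty<r$ and that $\sum_Sb_Sz^S$ has no zero for $\|z\|_\infty<r'$, where $z^S=\prod_{x\in S}z_x$. Then $\sum_Sa_Sb_Sz^S$ has no zero for $\|z\|_\infty<rr'$ (Asano contraction; see \cite{Hin}).
\end{enumerate}

\begin{lemma}\label{box}
Let $P$ be real stable in $k$ variables and let $r\in(0,\infty)^k$.
\begin{enumerate}
\item[(a)] If $P$ has no zero on some continuous path in $\bb R^k$ from $-r$ to $r$, then it has no zero in the box $\prod_i(-r_i,r_i)$.
\item[(b)] If $P$ is multi-affine and has no zero in this box, then it has no zero in the polydisc $\{|z_i|<r_i\text{ for all }i\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The top-degree homogeneous part of $P$ is stable by (S1), so it does not vanish on $(0,\infty)^k$. Hence, for $z\in\bb R^k$ and $h\in(0,\infty)^k$, the polynomial $s\mapsto P(z+sh)$ has constant degree. By stability its roots are real. When $P(z)\ne0$, let $n(z)$ be the number of positive roots, with multiplicity. By continuity of the roots, $n(z)$ does not depend on $h$ and is locally constant on $\{P\ne0\}$. Thus $n(-r)=n(r)$.

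If $z<z'$ coordinatewise and $P(z)P(z')\ne0$, the choice $h=z'-z$ shows that $n(z)-n(z')$ counts the zeros on the segment $[z,z']$. A zero $z$ in the box would therefore give, for small $s>0$, the contradiction $n(-r)\ge n(z-s1)>n(z+s1)\ge n(r)$.

(b) Substitute $z_i=r_i(w_i-1)/(w_i+1)$ and multiply by $\prod_i(w_i+1)$. The result is multi-affine, real stable and of constant sign on $(0,\infty)^k$. Its coefficients therefore have a common sign, and (S4) applies.
\end{proof}

A random set $R\subset V$ is \emph{strongly Rayleigh} if $\bb E\prod_{x\in R}w_x$ is stable. The next lemma is the source of the factor $1/\delta$ in Theorem \ref{t4}.

\begin{lemma}\label{bar}
Let $R,R'$ be independent strongly Rayleigh sets, each containing any given site with probability at most $\delta$. Then $\bb E(1-a)^{|R\cap R'|}>0$ for all $a\le1/(8\delta)$.
\end{lemma}

\begin{proof}
We may assume that $a\ge0$. Put $\varphi=2\delta$. Call a multi-affine real stable polynomial $P$ \emph{good} if $P(0)>0$, and if $P(z)\ge0$ whenever all coordinates of $z$ are at least $-1/\varphi$ and at most one is negative. A good polynomial has non-negative coefficients.

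\emph{Step 1: $P_R(z):=\bb E\prod_{x\in R}(\frac12+z_x)$ is good.} Fix $x$ with $\bb P(x\in R)>0$. Setting $w_y=s$ for all $y\ne x$, write $\bb E\prod_{y\in R}w_y=A(s)+w_xB(s)$. By (S1) and (S4), $F:=A/B$ is holomorphic with non-negative real part on $\{\operatorname{Re}s>0\}$. Harnack's inequality gives $F(\frac12)\ge\frac12F(1)$, so
\[
\frac{\partial_xP_R(0)}{P_R(0)}=\frac1{F(\frac12)+\frac12}\le\frac2{F(1)+1}=2\,\bb P(x\in R)\le\varphi .
\]
By (S3), $\partial_xP_R\le\varphi P_R$ on the whole non-negative orthant. Hence $P_R$ is good, and so is $P_R(z)P_{R'}(z')$.

\emph{Step 2: if $P$ is good, so is $\tilde P:=(P-a\partial_i\partial_jP)|_{z_i=z_j=1/2}$.} Fix the other variables, all at least $-1/\varphi$ and at most one negative. Write
\[
P=A+B_1z_i+B_2z_j+Ez_iz_j,\qquad B:=B_1+B_2,\qquad q(s):=A+Bs+Es^2 .
\]
Since $P\ge0$ for $z_i,z_j\ge0$, these coefficients are non-negative. We claim that
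\begin{equation}\label{BE}
B\ge E/(2\varphi).
\end{equation}
Let bars denote the same quantities after the negative variable, if there is one, has been replaced by $0$. Then $\bar A>0$. Setting $z_i$ or $z_j$ equal to $-1/\varphi$ shows that $\bar B_l\le\varphi\bar A$ and $\bar E\le\varphi\bar B_l$ for $l=1,2$. Thus $\bar q$ is positive and non-decreasing on $I:=(-\frac1{2\varphi},0)$.

If the negative variable is $z_l$, then $q/\bar q=1+z_l\,\partial_lP/P$, with the last quotient evaluated at $z_l=0$, $z_i=z_j=s$. By (S3), $q/\bar q$ is non-decreasing on $I$. This is trivially true if no variable is negative. Now let $s\in I$. If $q(s)\le0$, then $B\ge E|s|$. If $q(s)>0$, then $q'(s)\ge0$, so $B\ge2E|s|$. Letting $s\downarrow-\frac1{2\varphi}$ proves \eqref{BE}.

Since $a\le1/(4\varphi)$, we obtain $\tilde P=A+\frac12B+(\frac14-a)E\ge A\ge0$. In particular $\tilde P(0)\ge P(0)>0$, and $\tilde P$ is stable by (S1) and (S2).

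\emph{Step 3.} Start from $P_R(z)P_{R'}(z')$ and apply Step 2 to every pair $(z_x,z_x')$. The resulting positive constant is
\[
\sum_{S\subset V}(-a)^{|S|}\,\bb P(S\subset R)\,\bb P(S\subset R')=\bb E(1-a)^{|R\cap R'|}.\qedhere
\]
\end{proof}

Recall the graphical construction of the process. Each edge rings at rate $c_{xy}$, and then its two values are exchanged. Each site rings at rate $\kappa(x)$, and then its value is resampled. Starting from $x$ at time $t$, follow the exchanges backwards, until either a ring of the current site $x'$ is met or time $0$ is reached at a site $x'$. Given $z,\beta\in\bb C^V$, put $b_x=\beta_{x'}$ in the first case and $b_x=z_{x'}$ in the second. Let $R_t$ be the set of sites $x$ of the second kind, so that $\bb P(x\in R_t)=r_t(x)$. Define
\[
K_t(z,w,\beta):=\bb E\prod_x(1-w_xb_x).
\]
This polynomial is multi-affine in $(z,w)$ and equals $1$ at $w=0$. If $\beta=2\rho-1$ and the initial spins are independent with means $z$, then, given the rings, the spins at time $t$ are independent with means $b_x$. In that case $K_t$ is the expectation of $\prod_x(1-w_x\xi(x))$ at time $t$.

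The next lemma is the preservation of stability from \cite{BBL,Wag}, with the initial and reservoir data kept as variables.

\begin{lemma}\label{stab}
$K_t$ is real stable in $(z,w,\beta)$. In particular, $R_t$ is strongly Rayleigh.
\end{lemma}

\begin{proof}
Fix $z,\beta\in\bb H^V$. Then $K_0=\prod_x(1-w_xz_x)$ is stable in $w$. A ring of the edge $\{x,y\}$ exchanges $w_x$ and $w_y$. A ring of the site $x$ replaces $K=A+Bw_x$ by $(1-w_x\beta_x)A$. By Trotter's formula and (S1), it suffices to show that performing one of these operations with probability $p$ preserves stability. For edges this is (S2).

For a site, let the other variables lie in $\bb H$. Then $A\ne0$ by (S1), and the stability of $K$ means that $\operatorname{Im}(B/A)\le0$. The new polynomial is $Aw_x\big(1/w_x+(1-p)B/A-p\beta_x\big)$. For $w_x\in\bb H$ the last factor has negative imaginary part, as required.

Finally, $\bb E\prod_{x\in R_t}w_x=K_t(1,1-w,0)$, and a real stable polynomial has no zero with all variables in the lower half-plane.
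\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
Put $L=\eps/(16\delta)$. We first show that, for any $t\ge0$ and $\delta=\delta(t)$,
\begin{equation}\label{K}
K_t(z,w,2\rho-1)\ne0\qquad\text{if }\|z\|_\infty<L\text{ and }\|w\|_\infty<Y .
\end{equation}
Cut the graphical construction at time $t/2$. Let $R$ be the set of sites whose backward path from that time survives down to time $0$. Let $R'$ be the set of sites whose forward path survives up to time $t$. These sets are independent, both have the law of $R_{t/2}$, and $|R_t|=|R\cap R'|$.

Let $\beta_0=1-\frac32\eps$ and $s\in[0,Y]$. Then $1-s\beta_0\ge\eps Y/2$ and, for constant vectors,
\[
K_t(L,s,\beta_0)=(1-s\beta_0)^N\,\bb E(1-a)^{|R_t|},\qquad a=\frac{s(L-\beta_0)}{1-s\beta_0}\le\frac{2L}\eps=\frac1{8\delta}.
\]
This is positive by Lemma \ref{bar}, and it equals $K_t(-L,-s,-\beta_0)$. Since $K_t=1$ when $w=0$, we obtain a zero-free path from $-(L,Y,\beta_0)$ to $(L,Y,\beta_0)$. As $\|2\rho-1\|_\infty<\beta_0$, Lemma \ref{box}(a) followed by Lemma \ref{box}(b) proves \eqref{K}.

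Taking $z=0$ and $t\to\infty$ in \eqref{K}, Hurwitz's theorem shows that $\sum_S\bar\mu(\xi^S)w^S$ has no zero for $\|w\|_\infty<Y$. Now let $\delta\le\eps/160$ and $(\theta,w)\in\mc D$, so that $2+3|\theta|\le L$. By \eqref{K}, the multi-affine polynomial
\[
\sum_Sa_S\zeta^S:=K_t\big((1-\theta)\zeta+\theta(2u_0-1),-w,2\rho-1\big)
\]
has no zero for $\|\zeta\|_\infty<2$. By the definition of $\nu^\theta$ we have $Z(\theta,w)=\sum_Sa_S\,\bar\mu(\xi^S)$, which is non-zero by (S5).
\end{proof}

\section{Influences and the Poincar\'e inequality}\label{s5}

Assume that $\delta=\delta(t)\le\delta_0$. Let $M_x(\theta,w)$ be the value of $\partial_{w_x}Z/Z$ at $w_x=0$. Since $Z=Z|_{w_x=0}\,(1+w_xM_x)$ has no zero for $|w_x|<Y$, we have
\begin{equation}\label{M}
|M_x|\le1-\eps\qquad\text{on }\mc D .
\end{equation}
We view $\omega\in\{-1,0,1\}^V$ as a partial observation of the spins, where $\omega_x=0$ means that $x$ is hidden. For $\theta\in[0,1]$, the number $Z(\theta,\omega)$ is the $\mu^\theta$-probability of the observed values, multiplied by $2$ for each observed site. Also, $M_x(\theta,\omega)$ is the conditional mean of $\xi(x)$ given the other observed spins. Therefore:
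\begin{equation}\label{ell}
\text{all one-site conditional probabilities of $\mu^\theta$ lie in $[\eps/2,1-\eps/2]$.}
\end{equation}
On partial observations, define
\[
\Lambda^\theta:=\log Z(\theta,\cdot),\qquad S^\theta:=\partial_\theta\Lambda^\theta,\qquad f^\theta:=\Lambda^\theta-\Lambda^0 .
\]
For a function $F$ of $\omega$, let $|F|_x(\omega)$ be its largest absolute increment when only $\omega_x$ varies. For $y\ne x$, let $|F|_{xy}(\omega)$ be its largest absolute mixed second difference when only $\omega_x$ and $\omega_y$ vary. We set $|F|_{xx}=0$.

\begin{proposition}\label{inf}
For $\theta\in[0,1]$ and all $x$ and $\omega$, the quantity $|F|_x+\sum_y|F|_{xy}$ is at most $C$ if $F=\Lambda^\theta$, and at most $C\delta$ if $F=S^\theta$ or $F=f^\theta$.
\end{proposition}

\begin{proof}
We first show that if $\Phi$ is holomorphic on $\{\|w\|_\infty<Y\}$ and $|\Phi|\le1$, then
\begin{equation}\label{diff}
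\sum_y|\Phi(\omega^{y\to\omega_y'})-\Phi(\omega)|\le C\qquad\text{for all }\omega,\omega'\in[-1,1]^V .
\end{equation}
Map each disc conformally onto the unit disc, sending $\omega_y$ to $0$. The image of $\omega_y'$ has modulus at most $r=2Y/(1+Y^2)<1$. In the new variables $\zeta$, let $a_{y,j}$ be the Taylor coefficient of $\zeta_y^j$. The homogeneous part of degree $j\ge1$ is bounded by $1$ on the unit polydisc. Averaging it over multiplication of each variable by the $j$-th roots of unity leaves $\sum_ya_{y,j}\zeta_y^j$. Hence $\sum_y|a_{y,j}|\le1$, and \eqref{diff} holds with $C=r/(1-r)$.

For $a=\pm1$ we have $\Lambda^\theta(\omega^{x\to a})-\Lambda^\theta(\omega^{x\to0})=\log(1+aM_x(\theta,\omega))$. By \eqref{M}, the right-hand side is holomorphic and bounded by $C$ on $\mc D$. By Cauchy's estimate, its $\theta$-derivative is bounded by $C\delta$ for $|\theta|\le1$. Applying \eqref{diff} to these two functions gives the bounds for $\Lambda^\theta$ and $S^\theta$. The bound for $f^\theta$ follows by integration in $\theta$.
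\end{proof}

\begin{proposition}\label{cov}
We have $\frac\eps4I\le\Sigma\le\frac12I$ and $\|\Sigma^{-1}\|_{\infty\to\infty}\le4/\eps$, and each row of $\Sigma$ has $\ell^1$-norm at most $\frac12$. For $\theta\in[0,1]$ and $\|h\|_\infty\le\frac12$, let $\Sigma(\theta,h)$ be the covariance matrix of $\eta$ under the probability measure proportional to $e^{\ip h\eta}\mu^\theta$. Then $\|\Sigma(\theta,h)-\Sigma\|_{2\to2}\le C(\delta+\|h\|_\infty)$.
\end{proposition}

\begin{proof}
The first assertions do not involve $t$, so for them we may take $t$ large. For $y\ne x$ we have $\partial_{w_y}M_x(0,0)=4\Sigma(x,y)$. Apply the Schwarz--Pick lemma to $\zeta\mapsto YM_x(0,Y\zeta a)$, where $a$ is a vector of signs. This gives
\[
4\sum_{y\ne x}|\Sigma(x,y)|\le Y^{-2}-M_x(0,0)^2\le4\Sigma(x,x)-\eps .
\]
Thus $\Sigma$ is diagonally dominant with margin $\eps/4$, and the first assertions follow.

The tilted mean of $\xi(x)$ is $\Phi_x=(w_x+M_x)/(1+w_xM_x)$, where $w_y=\tanh(h_y/2)$. It is holomorphic and bounded by $C$ for $|\theta|<\eps/(60\delta)$ and complex $h$ with $\|h\|_\infty<1$. Row $x$ of $\Sigma(\theta,h)$ is $\frac12\nabla_h\Phi_x$. For every sign vector $a$, Cauchy's estimate bounds $\ip a{\nabla_h\Phi_x}$ by $C$ when $\|h\|_\infty<\frac34$. A second application bounds its variation between $(0,0)$ and $(\theta,h)$ by $C(\delta+\|h\|_\infty)$. This controls the $\ell^1$-norms of the rows of the symmetric matrix $\Sigma(\theta,h)-\Sigma$, and hence its operator norm.
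\end{proof}

Write $\nabla_xg(\eta)=g(\eta^{x\to1})-g(\eta^{x\to0})$, and let $\Gamma g=\mf Lg^2-2g\mf Lg$ be the carr\'e du champ. The next proof is an interpolation of Bakry--\'Emery type \cite{BGL}.

\begin{proposition}\label{poi}
For all $t\ge0$, $\theta\in[0,1]$ and $g:\{0,1\}^V\to\bb R$, we have $\Var_{\mu^\theta_t}(g)\le\mu_t^\theta(|\nabla g|^2)$.
\end{proposition}

\begin{proof}
We claim that $\mf L|\nabla g|^2-2\ip{\nabla g}{\nabla\mf Lg}\ge\Gamma g$, for any reservoir densities in $[0,1]$. Both sides are linear in $\mf L$, so it suffices to consider one edge or one reservoir of rate $1$.

For an edge $\{x,y\}$, the left-hand side is $|\nabla\mf Lg|^2$. Since $\mf Lg$ vanishes when $\eta(x)=\eta(y)$, we have $(\nabla_x\mf Lg)^2\ge(\mf Lg)^2=\Gamma g$. For a reservoir at $x$, Jensen's inequality gives $J_x|\nabla g|^2\ge(\nabla_xg)^2+|\nabla J_xg|^2$. The left-hand side is then at least $(\nabla_xg)^2+|\nabla J_xg-\nabla g|^2\ge\Gamma g$.

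By the claim, $s\mapsto P_s\big(|\nabla P_{t-s}g|^2-(P_{t-s}g)^2\big)$ is non-decreasing. Hence
\[
P_t|\nabla g|^2-P_tg^2\ge|\nabla P_tg|^2-(P_tg)^2 .
\]
Integrating, we see that $P_t$ preserves the stated Poincar\'e inequality. The inequality holds for product measures, and therefore for $\bar\mu$. For $\theta<1$, the measure $\nu^\theta$ is obtained from $\bar\mu$ by running the dynamics with $c=0$, $\kappa=1$ and $\rho=u_0$ for time $-\log(1-\theta)$. So the inequality holds for every $\nu^\theta$, and then for $\mu_t^\theta$.
\end{proof}

\section{Total variation distance and relative entropy}\label{s6}

In this section we prove Theorem \ref{t5}. Fix $\theta$ and write $\mu=\mu^\theta$ and $f=f^\theta$. Sample $\eta$ from $\mu$, and let $(T_x)$ be independent uniform variables on $[0,1]$. Define $\omega_s(x):=\xi(x)\mathbf 1\{T_x\le s\}$. Then $f(\omega_s)$ is the log-likelihood ratio of the observation $\omega_s$. In particular $f(\omega_0)=0$ and $f(\omega_1)=\log(\mu/\bar\mu)(\eta)$. For any function $F$, differentiating the law of the observed set gives
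\begin{equation}\label{russo}
\frac d{ds}\bb EF(\omega_s)=\sum_x\bb E\big[F(\omega_s^{x\to\xi(x)})-F(\omega_s^{x\to0})\big].
\end{equation}

Let $q_x(\omega)$ and $p_x(\omega)$ be the conditional probabilities of $\xi(x)=1$, given the observed spins other than $x$, under $\mu$ and $\bar\mu$ respectively. Let $k_x(\omega)$ be the relative entropy of the Bernoulli law $q_x$ with respect to the Bernoulli law $p_x$. The increment $\zeta_x:=f(\omega_s^{x\to\xi(x)})-f(\omega_s^{x\to0})$ satisfies
\begin{equation}\label{zeta}
|\zeta_x|\le C\delta,\qquad\bb E[e^{-\zeta_x}\mid\omega_s^{x\to0}]=1,\qquad\bb E[\zeta_x\mid\omega_s^{x\to0}]=k_x(\omega_s).
\end{equation}
Put $U:=\sum_xk_x$ and $H_s:=\bb Ef(\omega_s)$. Then $H_0=0$, $H_1=H$, and $\dot H_s=\bb EU(\omega_s)\ge0$ by \eqref{russo}.

\begin{lemma}\label{U}
For all $s\in[0,1]$, $\Var U(\omega_s)\le C\delta^2\dot H_s$.
\end{lemma}

\begin{proof}
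Let $d_x=q_x-p_x$. Then $k_x=\psi(p_x,q_x)d_x^2$, where $\psi$ is smooth and positive on $[\eps/2,1-\eps/2]^2$. Moreover,
\[
p_x=\tfrac12e^{\Lambda^0(\omega^{x\to1})-\Lambda^0(\omega^{x\to0})},\qquad d_x=p_x\big(e^{f(\omega^{x\to1})-f(\omega^{x\to0})}-1\big),
\]
so $|d_x|\le C\delta$. Put $A_{xy}=|f|_{xy}(\omega)+\delta|\Lambda^0|_{xy}(\omega)$. By Proposition \ref{inf}, this symmetric matrix has operator norm at most $C\delta$.

Let $\omega'$ differ from $\omega$ only at $y$, and use primes for values at $\omega'$. Then $|d_x-d_x'|\le CA_{xy}$ and $|\psi-\psi'|\le CA_{xy}/\delta$. Since $d_x^2-d_x'^2\le2|d_x||d_x-d_x'|$, we get
\[
k_x-k_x'=d_x^2(\psi-\psi')+\psi'(d_x^2-d_x'^2)\le CA_{xy}|d_x| .
\]
Consequently,
\begin{equation}\label{one}
\sum_y\max_a\big(U(\omega)-U(\omega^{y\to a})\big)_+^2\le C\delta^2\sum_xd_x^2\le C\delta^2U(\omega).
\end{equation}

Now write $\Var U=\bb E\Var(U|T)+\Var\bb E[U|T]$. Apply Proposition \ref{poi} to the first term, and the Efron--Stein and Jensen inequalities to the second. This bounds $\Var U$ by the sum over $y$ of the mean squared changes of $U$ when $\xi(y)$ is flipped or $T_y$ is resampled. Resampling is symmetric, and by \eqref{ell} a flip changes probabilities by a factor of at most $2/\eps$. At the cost of a constant we may therefore keep only the decreases of $U$, and \eqref{one} concludes the proof.
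\end{proof}

\begin{proof}[Proof of Theorem \ref{t5}]
We begin with the variance. By \eqref{zeta}, $k_x$ is the conditional mean of $\zeta_x-1+e^{-\zeta_x}$. Hence the conditional mean of $\zeta_x^2$ is at most $2(1+C\delta)k_x$. Since $|f(\omega_s^{x\to0})-f(\omega_s)|\le C\delta$, formula \eqref{russo} gives
\[
\frac d{ds}\Var f(\omega_s)\le2\Cov\big(f(\omega_s),U(\omega_s)\big)+2(1+C\delta)\dot H_s .
\]
Let $W^2=\max_s\Var f(\omega_s)$. Lemma \ref{U} and the bound $\int_0^1\dot H_s^{1/2}ds\le\sqrt H$ give $W^2\le C\delta W\sqrt H+2(1+C\delta)H$. This implies $W^2\le2(1+C\delta)H$.

Next let $F(z)=(1-e^{-z})_+$. The quantity $\bb EF(f(\omega_s))$ is the total variation distance between the laws of the observation under $\mu$ and under $\bar\mu$. It is at most $\|\mu-\bar\mu\|_{\TV}$, with equality at $s=1$. For a standard Gaussian $X$, put
\[
\Psi(z,a):=\bb EF(z+a+\sqrt{2a}\,X),\qquad\text{so that}\quad\Psi(0,a)=\mc G(\sqrt{2a}).
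\]
Since $F'+F''$ is the Dirac mass at $0$,
\[
\partial_a\Psi=\partial_z\Psi+\partial_z^2\Psi=g(z,a):=(4\pi a)^{-1/2}e^{-(z+a)^2/4a}.
\]
Note that $0\le g\le a^{-1/2}$ and $|\partial_zg|\le1/a$. Solving the equation in $z$, for fixed $a$, gives
\[
\Psi(z+\zeta)-\Psi(z)=\partial_z\Psi(z)(1-e^{-\zeta})+\int_0^\zeta(1-e^{r-\zeta})\,g(z+r)\,dr .
\]
For either sign of $\zeta$, the last term is the integral of $g$ against a positive measure of mass $\zeta-1+e^{-\zeta}$. Take $z=f(\omega_s^{x\to0})$ and $\zeta=\zeta_x$. By \eqref{zeta}, the conditional mean of the left-hand side is $k_x\big(g(z,a)+O(\delta/a)\big)$. Here $z$ may be replaced by $f(\omega_s)$, with an error of the same order.

Fix $s_0\in(0,1]$ and put $a_s=\delta^2+H_{s_0}-H_s$ for $s\le s_0$. By \eqref{russo} and Lemma \ref{U},
\[
\Big|\frac d{ds}\bb E\Psi(f(\omega_s),a_s)\Big|\le\big|\Cov\big(g(f(\omega_s),a_s),U(\omega_s)\big)\big|+C\delta\frac{\dot H_s}{a_s}\le C\delta\Big(1+\frac{\dot H_s}{a_s}\Big).
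\]
Integrate over $[0,s_0]$, and use $|\Psi(z,a+\delta^2)-\Psi(z,a)|\le2\delta$ at both ends. We obtain
\[
\big|\bb EF(f(\omega_{s_0}))-\mc G(\sqrt{2H_{s_0}})\big|\le C\delta\big(1+\log(1+H_{s_0}/\delta^2)\big).
\]
If $H\le1/\delta$, the choice $s_0=1$ proves the theorem. Otherwise choose $s_0$ with $H_{s_0}=1/\delta$. Since $\mc G(\sqrt{2/\delta})\ge1-C\delta$, both $\|\mu-\bar\mu\|_{\TV}$ and $\mc G(\sqrt{2H})$ then lie in $[1-C\delta\log(e/\delta),1]$.
\end{proof}

\section{Computation of the relative entropy}\label{s7}

In this section we prove Theorem \ref{t6}. Let $\delta=\delta(t/2)$, so that Section \ref{s5} applies with this $\delta$ at all times $s\in[t/2,t]$. On full configurations, $S_s^\theta=\partial_\theta\log\mu_s^\theta$. We first show that this function is almost linear when its Dirichlet form is moderate. The proof uses a moving-particle estimate, as is usual in hydrodynamic limits \cite{KL}, arranged so that only four sites are altered at any moment.

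\begin{lemma}\label{lin}
Let $s\in[t/2,t]$, $\theta\in[0,1]$, $\mu=\mu_s^\theta$ and $g=S_s^\theta$. There is $h\in\bb R^V$ such that
\[
\Var_\mu\big(g-\ip h\eta\big)\le C\tau\log^2N\;\mu(\Gamma g)+Cm\delta^2 .
\]
\end{lemma}

\begin{proof}
Let $x\ne y$ lie in a common block, and let $W_{xy}$ be the value of $g$ when $(\eta(x),\eta(y))$ is set to $(1,0)$, minus its value when this pair is set to $(0,1)$. By Proposition \ref{inf}, $|W_{xy}|\le C\delta$. We claim that
\begin{equation}\label{move}
\mu(W_{xy}^2)\le C\log^2N\,|\Pi_{xy}|\sum_{e\in\Pi_{xy}}\mu\big((g(\eta^e)-g(\eta))^2\big)+C\delta^2/N .
\end{equation}
By \eqref{ell}, we may restrict the left-hand side to $\eta(x)=1$, $\eta(y)=0$. Let $\ell=\lceil4\eps^{-1}\log N\rceil$. By \eqref{ell} again, the probability that $\Pi_{xy}$ contains $\ell$ consecutive empty sites is at most $N(1-\eps/2)^\ell\le1/N$. Such configurations contribute at most $C\delta^2/N$.

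For any other $\eta$, number the sites of the path $0,\dots,j$. Let $0=i_1<\dots<i_p$ be the occupied ones, and put $i_{p+1}=j$. Move the particle at $i_p$ step by step to $i_{p+1}$, then the particle at $i_{p-1}$ to $i_p$, and so on. This transforms $\eta$ into $\eta^{x,y}$ and uses each edge once.

Let $\eta'$ be the configuration just before the edge $\{l,l+1\}$ is used, where $i_q\le l<i_{q+1}$. One recovers $\eta$ from $\eta'$ by moving a particle from $l$ to $i_q$ and, if $q<p$, a particle from $j$ to $i_{q+1}$. Hence $\mu(\eta)\le(2/\eps)^4\mu(\eta')$. Since $i_{q+1}-i_q\le\ell$, at most $\ell^2$ configurations $\eta$ correspond to a given pair $(\eta',l)$. The Cauchy--Schwarz inequality now gives \eqref{move}.

Put $F_x=\nabla_xg$ and $A_{xy}=\nabla_y\nabla_xg$, so that $A_{xx}=0$. By Proposition \ref{inf}, the rows of the symmetric matrix $A$ have $\ell^1$-norm at most $C\delta$. Also,
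\[
F_x-F_y=W_{xy}+(\eta(y)-\eta(x))A_{xy}.
\]
Let $F_B$ be the average of $F_x$ over the block $B$. By \eqref{move} and the definition of $\tau$,
\[
\sum_B\sum_{x\in B}\mu\big((F_x-F_B)^2\big)=\sum_B\frac1{2|B|}\sum_{x,y\in B}\mu\big((F_x-F_y)^2\big)\le C\tau\log^2N\,\mu(\Gamma g)+Cm\delta^2 .
\]
By Proposition \ref{poi}, $|B|\Var_\mu(F_B)\le\mu(|A\mathbf 1_B|^2)/|B|\le C\delta^2$. Define $h(x)=\mu(F_B)$ for $x\in B$. Proposition \ref{poi} bounds $\Var_\mu(g-\ip h\eta)$ by $\sum_x\mu((F_x-h(x))^2)$, and the last two estimates finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t6}]
For the lower bound, let $h=\Sigma^{-1}v_t$. Since $|v_t|\le r_t\le\delta$, Proposition \ref{cov} gives $\|h\|_\infty\le C\delta$. The entropy inequality, Taylor's formula and Proposition \ref{cov} yield
\[
H(\mu_t|\bar\mu)\ge\ip h{v_t}-\log\bar\mu\big(e^{\ip h{\eta-u}}\big)\ge\|v_t\|_*^2-\tfrac12(1+C\delta)\|v_t\|_*^2 .
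\]

For the upper bound, consider the Fisher information $\sigma_s(\theta)^2:=\mu_s^\theta((S_s^\theta)^2)$, and put $H(\theta)=H(\mu_t^\theta|\bar\mu)$. By the variance bound of Theorem \ref{t5},
\[
H'(\theta)=\Cov_{\mu_t^\theta}(S_t^\theta,f^\theta)\le(1+C\delta)\,\sigma_t(\theta)\sqrt{2H(\theta)} .
\]
As $H(0)=0$, it follows that
\begin{equation}\label{HF}
\sqrt{2H(\mu_t|\bar\mu)}\le(1+C\delta)\sup_{\theta\in[0,1]}\sigma_t(\theta).
\end{equation}

Fix $\theta$ and let $s\in[t/2,t]$. Both $\mu_s^\theta$ and $S_s^\theta\mu_s^\theta=\partial_\theta\mu_s^\theta$ solve the forward equation. Therefore
\[
\frac d{ds}\sigma_s^2=\mu_s^\theta\big(2S_s^\theta\,\mf LS_s^\theta-\mf L(S_s^\theta)^2\big)=-\mu_s^\theta(\Gamma S_s^\theta).
\]
The function $S_s^\theta$ is centered, and its covariance with $\eta$ is $\partial_\theta(u+\theta v_s)=v_s$. By Proposition \ref{cov}, its orthogonal projection onto the affine functions has squared norm $\ip{v_s}{\Sigma(\theta,0)^{-1}v_s}\le(1+C\delta)\|v_s\|_*^2$. Lemma \ref{lin} bounds the squared norm of the remainder. With $a=C\tau\log^2N$, we obtain
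\[
\sigma_s^2+a\frac d{ds}\sigma_s^2\le(1+C\delta)\|v_s\|_*^2+Cm\delta^2 .
\]
Let $I=[t-a\log N,t]$, which is contained in $[t/2,t]$ because $\chi\le\delta_0$. Propositions \ref{inf} and \ref{poi} give $\sigma_s^2\le CN\delta^2$ on $I$. Integrating the differential inequality over $I$, we find
\begin{equation}\label{FI}
\sigma_t^2\le(1+C\delta)\max_{s\in I}\|v_s\|_*^2+Cm\delta^2 .
\end{equation}

Finally, expand $v_s-v_t$, for $s\in I$, in eigenvectors of $-\Delta$. The eigenvalues below $4\log N/t$ contribute at most $(e^{4a\log^2N/t}-1)|v_t|\le C\chi|v_t|$ to its Euclidean norm. The others contribute at most $N^{-2}|v_0|\le1/N$. Since $\|\cdot\|_*$ is equivalent to the Euclidean norm, $\|v_s\|_*\le(1+C\chi)\|v_t\|_*+C/N$. Together with \eqref{HF} and \eqref{FI}, this proves the theorem.
\end{proof}

\appendix

\section{The stationary covariance on the cube}

Identify $\bb R^{V_n}$ with a subspace of $L^2([0,1]^d)$ through the isometry $e_k^n\mapsto e_k$. Let $\Sigma_n$ be the stationary covariance matrix, extended by $\frac12I$ on the orthogonal complement.

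\begin{lemma}\label{la}
Formula \eqref{C} defines an operator with $\frac\eps4I\le\mc C\le\frac12I$, and $\Sigma_n^{-1}\to\mc C^{-1}$ strongly.
\end{lemma}

\begin{proof}
The function $u^n$ is discrete harmonic with boundary values $\varrho(\cdot/n)$. By the invariance principle, $u^n(x)-\bar u(x/n)\to0$ uniformly for $x/n$ in a compact subset of the open cube.

We claim that $\Sigma_n(x,y)\to0$ uniformly over neighbors $x,y$ in such a set. Fix $K$, and trace $x$ and $y$ backwards for time $s=K/n^2$, to sites $X$ and $X'$. With probability tending to one, they are not killed and they move a distance $o(n)$. By stationarity,
\[
\Sigma_n(x,y)=\bb E[\Sigma_n(X,X');\text{ both survive}]+o(1).
\]
Apply (S3) at $w=0$ to $K_s(\mathbf 1_{\{x,y\}},w,0)$. By time reversal, this gives $\bb P(\{X,X'\}=\{x',y'\})\le p(x')p(y')$, where $p=e^{s\Delta}\mathbf 1_{\{x,y\}}$. By the row bound in Proposition \ref{cov}, the expectation above is at most $|p|^2$ in absolute value. The return probability of simple random walk gives $|p|^2\le CK^{-d/2}$. Letting $n\to\infty$ and then $K\to\infty$ proves the claim. In particular, $\bar\mu((\eta(x)-\eta(y))^2)-2\bar u(1-\bar u)(x/n)\to0$ for such neighbors.

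Let $Q$ be the symmetric bilinear form with $Q(h,h)=\bar\mu(\Gamma\ip h\eta)$, that is,
\[
Q(h,h)=\sum_{\{x,y\}}c_{xy}\,\bar\mu\big((\eta(x)-\eta(y))^2\big)(h(x)-h(y))^2+\sum_x\kappa(x)\pi_xh(x)^2,
\]
where $\pi_x\in[0,1]$ is the stationary probability that a resampling changes $\eta(x)$. Then $0\le Q(h,h)\le\ip h{-\Delta h}$. Since $\mf L\ip h{\eta-u}=\ip{\Delta h}{\eta-u}$, stationarity gives
\[
(\lambda_j^n+\lambda_k^n)\ip{e_j^n}{\Sigma_ne_k^n}=Q(e_j^n,e_k^n).
\]
The reservoir terms in $Q(e_j^n,e_k^n)$ are $O(1/n)$, and the edge terms form a Riemann sum. Hence the matrix elements of $\Sigma_n$ converge to \eqref{C}. Proposition \ref{cov} then gives the bounds on $\mc C$.

Bessel's inequality for the scalar product $\ip\cdot{-\Delta\,\cdot}$ gives $\sum_kQ(e_j^n,e_k^n)^2/\lambda_k^n\le\lambda_j^n$. Therefore, for every $M>0$,
\[
\sum_{k:\,\lambda_k^n>M}\ip{e_j^n}{\Sigma_ne_k^n}^2\le\lambda_j^n/M .
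\]
As $\lambda_k^n\ge4|k|^2$, it follows that $\Sigma_ne_j\to\mc Ce_j$ in norm. Thus $\Sigma_n\to\mc C$ strongly. The inverses are uniformly bounded, so they also converge strongly.
\end{proof}

\section{Two examples}\label{sb}

In both examples $\rho\equiv\frac12$, so that $\bar\mu$ is uniform.

\subsection*{The mean density does not always determine the distance}
Take $n$ disjoint edges of conductance $1$, with $\kappa\equiv1$, and start each edge from the configuration $(1,0)$. At time $t=\frac14\log n$ we have $\delta(t)=e^{-t/2}\to0$ and $\|v_t\|_*^2=2ne^{-6t}\to0$. However, the product of the two spins of an edge has mean $-e^{-2t}=-n^{-1/2}$. The central limit theorem for the sum of these products gives $\liminf D\ge\mc G(1)>0$.

\subsection*{Times far beyond relaxation do not suffice}
Let $A\to\infty$ and $J=\lceil e^{A^2}\rceil$. Take a binary tree with levels $1,\dots,J-1$, the root being at level $1$. Edges between levels $k$ and $k+1$ have conductance $Ak$, and each leaf has a reservoir of rate $2A(J-1)$. Attach one more site $o$ to the root, with conductance $1$. Start from the full configuration, and let $t=A+b$ with $b>0$ fixed.

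The function $\psi$ equal to $(2/3)^k$ on level $k$ and to $4/3$ at $o$ satisfies $-\Delta\psi\ge\psi/2$ for $A\ge3$. Hence the smallest eigenvalue of $-\Delta$ is at least $\frac12$, and $t$ is much larger than the relaxation time.

From level $k$, the particle reaches $o$ with probability at most $\sum_{j\ge k}(Aj2^j)^{-1}\le2^{1-k}/A$, by the series law for resistances. Until it does so, its level at time $s/A$ is a birth-and-death chain $X_s$, with birth rate $2k$ and death rate $k-1$, stopped at $J$. Without stopping, $X_s-1$ is a branching process with birth rate $2$, death rate $1$ and immigration rate $2$. Thus $e^{-s}X_s$ has an almost surely positive and finite limit. For the descendants of one individual, the corresponding limit vanishes with probability $\frac12$ \cite{AN}. It follows that the lifetime from the root is $A+o(1)$ in probability, and so $r_t(o)\to e^{-b}$. Since $e^{At}/J\to\infty$, the branching property also gives, uniformly in $k$,
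\[
\bb P_k(X_{At}<J)\le e\,\bb E_k\,e^{-X_{At}/J}\le o(1)\,(3/5)^{k-1}.
\]
Level $k$ has $2^{k-1}$ sites, so $\sum_{x\ne o}r_t(x)^2\to0$.

The density of $\mu_t$ is $\sum_S\bb P(S\subset R_t)\,\xi^S$, and $\bb P(S\subset R_t)\le\prod_{x\in S}r_t(x)$ by negative dependence \cite{BBL}. Hence this density equals $1+e^{-b}\xi(o)+o(1)$ in $L^2(\bar\mu)$. Therefore $D\to e^{-b}/2$, whereas the limit of $\mc G(\sqrt{2H})$ is asymptotic to $e^{-b}/\sqrt{2\pi}$ as $b\to\infty$. The two limits differ for large $b$.

\end{document}
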